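\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{ithm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Set up}
\numberwithin{equation}{subsection}
\newcommand{\BC}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\al}{\alpha}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\lam}{\lambda}
\newcommand{\sm}{\setminus}

\begin{document}

\title[Weakly pseudoconvex K\"ahler fibrations]{Positivity of twisted relative pluricanonical bundles on weakly pseudoconvex K\"ahler fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

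\noindent Abstract.
We prove that the relative $m$-Bergman kernel metric on $mK_{X/Y}+L$ is semi-positively curved for every weakly pseudoconvex K\"ahler fibration $X\to Y$, proper or not, when $L$ has a locally bounded semi-positive metric. Twisted pluricanonical forms extend from every smooth fiber with optimal estimates. No ample line bundle and no nefness of the canonical bundle are assumed. The proof rests on pluripotential theory and does not use the minimal model program.

\section{Introduction}

P\u aun and Takayama \cite[Theorem 1.1]{PT} proved that the twisted relative pluricanonical bundles of a projective morphism, and their direct images, carry canonical metrics of semi-positive curvature. We show that neither projectivity nor properness is needed. A complex manifold is \emph{weakly pseudoconvex} if it has a smooth plurisubharmonic (psh) exhaustion function.

\begin{ithm}\label{MT}
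Let $f:X\to Y$ be a holomorphic map of connected complex manifolds, submersive at some point, and let $Y_0$ be its set of regular values. Suppose that every point of $Y$ has a neighborhood whose inverse image is weakly pseudoconvex and K\"ahler. Let $(L,h)$ be a Hermitian line bundle on $X$ with locally bounded psh weights, and let $m\ge1$ be an integer. Then

{\rm (1)} there is a unique singular metric $B_m$ on $-(mK_{X/Y}+L)$ such that $\log B_m$ is psh (possibly $\equiv-\infty$) and $B_m|_{X_y}$ is the $m$-Bergman kernel metric $B_{m,y}$ for every $y\in Y_0$. In particular, if $B_{m,y}\not\equiv0$ for one $y\in Y_0$, then $B_m^{-1}$ is a singular Hermitian metric on $mK_{X/Y}+L$ with semi-positive curvature.

{\rm (2)} Let $\BB\subset Y$ be a coordinate ball centered at $y\in Y_0$, with $f^{-1}(\BB)$ weakly pseudoconvex and K\"ahler. Let $Q(u)$ be either $\|u\|_m^{2/m}$ or the Narasimhan--Simha form $g_m(u,u)$. Every $u\in H^0(X_y,mK_{X_y}+L)$ with $Q(u)<\infty$ extends to a section $U$ of $mK_{X/Y}+L$ on $f^{-1}(\BB)$ such that
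\[
\fint_{y'\in\BB}Q(U|_{X_{y'}})\le Q(u).
\]
\end{ithm}

Here $\fint$ is the mean value. The fiberwise objects are those of \cite{PT}:
\begin{gather*}
\|u\|_m^{2/m}=\int_{X_y}|u|^{2/m}h^{1/m},\qquad B_{m,y}=\sup_{\|u\|_m\le1}|u|^2,\\
g_m(u,u)=\int_{X_y}|u|^2B_{m,y}^{-(m-1)/m}h^{1/m},
\end{gather*}
with $0\cdot\infty=0$. The spaces of sections may have infinite dimension. Statement (2) for $g_m$ is the minimal extension property of \cite{HPS}, and it gives the Griffiths semi-positivity of these spaces (see \ref{Gr}). Neither pseudoconvexity nor the K\"ahler condition can be dropped (see \ref{sharp}). We do not treat unbounded weights on $L$, which \cite{PT} also considers for projective morphisms.

Let us recall what was known. The case $m=1$ follows from the optimal $L^2$ extension theorem \cite{GZ}, \cite{Cao}, \cite{ZZ1}. For $m\ge2$, an argument of Berndtsson and P\u aun \cite{BP} turns any extension into an optimal one, so the problem is to find one extension. On Stein manifolds Cartan's Theorem B does this. For projective families it is the invariance of plurigenera \cite{S2}, \cite{P1}. For proper K\"ahler maps, positivity with a fiberwise description over general points is due to Cao \cite{Cao} and Zhou--Zhu \cite{ZZ2}. The extension from all smooth fibers was obtained only recently. The case of nef canonical bundle is due to P\u aun and to Deng--Ning--Wang--Zhou \cite{DNWZ}, and the general case to Li--P\u aun--Wang--Zhou \cite{LPWZ}; see \cite{Tw} for twists. The proof in \cite{LPWZ} takes a normalized limit of twisted K\"ahler--Einstein metrics. It needs compact fibers, both to run the K\"ahler minimal model program \cite{HX} and to know that the volume of the fibers is constant.

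We also take such a limit, but both tools have to be replaced. For a submersion of relative dimension $n$ on a K\"ahler manifold $(X,\om)$, let $\theta$ be the curvature form of the metric induced by $\om$ on $K_{X/Y}$. The first ingredient extends results of Schumacher \cite{Sch}, P\u aun \cite{P2} and \cite{LPWZ}.

\begin{ithm}\label{KE}
Let $f:X\to Y$ be a submersion from a weakly pseudoconvex K\"ahler manifold, let $\beta\ge0$ be a smooth closed $(1,1)$-form, and put $\al=\theta+\beta$. On each fiber, let $\vp$ be the largest $\al$-psh function with $(\al+dd^c\vp)^n\ge e^{\vp}\om^n$. Then $\vp$ is $\al$-psh on $X$.
\end{ithm}

The proof is an iteration in the spirit of \cite{S2}, \cite{P1}, \cite{Ts}. There are no sections to work with, so we replace the Bergman kernel by the Monge--Amp\`ere energy needed to create a pole at a point. This is a non-linear relative of the Robin constant studied in \cite{LY}. The second ingredient removes the K\"ahler form $\ep\om$ that has to be included in $\beta$.

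\begin{ithm}\label{EXT}
Let $t:X\to\BC$ be a submersion from a weakly pseudoconvex K\"ahler manifold. Let $\theta_L$ be a smooth closed real $(1,1)$-form which has a locally bounded $\theta_L$-psh function $\vp_L$. Let $\psi$ be $(\theta+\theta_L)$-psh on $X_0=t^{-1}(0)$. Then every open set $X^\circ\Subset X$ carries a $(\theta+\theta_L)$-psh function $\Psi$ such that $e^{\psi-\Psi}\in L^q(X_0\cap X^\circ)$ for all $q<\infty$.
\end{ithm}

The volumes of the fibers may be infinite, and locally they may collapse as $\ep\to0$. In place of their constancy we prove a Harnack inequality for local volumes, uniform in $\ep$. The cut-off functions it needs come from Theorem \ref{KE} and Kiselman's minimum principle.

Section \ref{S2} contains two lemmas on Monge--Amp\`ere measures. Theorems \ref{KE}, \ref{EXT} and \ref{MT} are proved in \S\ref{S3}, \S\ref{S4} and \S\ref{S5} respectively.

\section{Subsolutions of Monge--Amp\`ere equations}\label{S2}

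\subsection{Prelude}\label{prel}

We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\al_\vp=\al+dd^c\vp$, where $\al$ is a smooth closed real $(1,1)$-form. An $\al$-psh function may be $\equiv-\infty$ on some components. Powers of currents are non-pluripolar products. We use Bedford--Taylor theory \cite{BT} freely, in particular balayage, plurifine locality, the comparison principle, and the following fact in dimension $k$:
\begin{equation}\label{contact}
\al_u^k\le\al_v^k\ \text{ on }\{u=v\},\quad\text{if $u\le v$ are locally bounded and $\al$-psh.}
\end{equation}

Let $\nu$ be a continuous semi-positive volume form and $\sigma\ge0$. For an $\al$-psh function $\vp$, the inequality $\al_\vp^k\ge e^{\sigma\vp}\nu$ has the same meaning for the non-pluripolar product, for the absolutely continuous part of $\al_\vp$, and in the viscosity sense. For bounded $\vp$ see \cite[\S1]{EGZ}; in general, take the maximum with a very negative smooth local subsolution. We then call $\vp$ a \emph{subsolution}. We use three standard properties.

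(i) Convex combinations of subsolutions are estimated by the concavity of $\det^{1/k}$ and of $\log\det$.

(ii) Regularized suprema and upper limits of subsolutions are subsolutions. This also holds for fiberwise subsolutions regularized on the total space: add $A|y-y_0|^2$ to a test function and let $A\to\infty$.

(iii) If $\sigma=1$ and $\al\le Ndd^c|z|^2$ on $\{|z|<r\}$, then $e^\vp\nu\le C_k(N+r^{-2})^k(dd^c|z|^2)^k$ at $0$. To see this, test with $-(k+1)\log(r^2-|z|^2)$.

\begin{lem}\label{appr}
Let $\vp\not\equiv-\infty$ be $\al$-psh on a connected K\"ahler manifold $(Z,\om)$, and let $Z'\Subset Z$. There are functions $\vp_j\ge\vp$ on $Z'$ tending to $\vp$ in $L^1$, numbers $\eta_j\downarrow0$, and modifications $\pi_j$ of $Z'$, such that
\[
\pi_j^*(\al+\eta_j\om+dd^c\vp_j)=\Om_j+[E_j].
\]
Here $\Om_j$ is a K\"ahler form, and $E_j$ is an effective real divisor whose support contains the exceptional locus.
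\end{lem}

\begin{proof}
Take Demailly's decreasing approximations with analytic singularities \cite{D1} and resolve their poles. Multiply them by a constant slightly less than $1$. Then add a small constant and a much smaller multiple of $\log|s_F|^2$, where $F$ lies over the poles and $-F$ is relatively ample. This does not lower the functions. After increasing $\eta_j$, the residual current is a K\"ahler current with bounded potentials. Regularize these from above by \cite{BK}.
\end{proof}

Note that $\vp\le\vp_j\le(\sup_{i\ge j}\vp_i)^*\downarrow\vp$. Hence a strict continuous upper bound for $\vp$ on a compact set holds for $\vp_j$ with $j$ large. Moreover the truncations converge in capacity, so for an open set $B$ and $O=B\cap\{\vp>-A\}$ we have
\begin{equation}\label{lsc}
\liminf_j\int_O\Om_j^k\ge\int_O\al_\vp^k .
\end{equation}

\begin{thm}\label{GL}
Let $\rho$ be a smooth psh exhaustion of a K\"ahler manifold $(Z,\Om)$, with regular value $c$. Let $\sigma_i>0$, and let $\nu_i$ be finitely many smooth semi-positive volume forms with positive sum. Then $\Om_u^k=\sum e^{\sigma_iu}\nu_i$ has a smooth solution on $\{\rho\le c\}$ with $\Om_u>0$ and zero boundary values.
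\end{thm}

This is \cite[Theorem 1.1]{GL}, since $A(e^\rho-e^c)$ is a subsolution for $A\gg0$. Components without boundary are covered by \cite[Theorem 1.4]{GL}, and the case $k=1$ is classical.

\subsection{Spreading the mass}

Let $Z$ be a component of $\{\rho<0\}$, where $\rho\ge-1$ is a smooth psh exhaustion of a $k$-dimensional K\"ahler manifold and $0$ is a regular value. Put $b=e^\rho$. Fix a ball $B_0\Subset Z$ and $C_0>0$.

\begin{lem}\label{spread}
There are $p\ge2k$ and $c>0$, depending only on these data, with the following property. Let $\al\le C_0\om$ and $N\ge1$. Let $\vp+Nb\not\equiv-\infty$ be $\al$-psh with $\al_{\vp+Nb}^k\ge C_0^{-1}e^\vp\om^k$, and put $v=N^{-p}\sup_Z|\rho|^pe^\vp$. Then there are $\ell\ge1$ and an $\al$-psh function $\chi$ on $Z$ such that
\begin{gather*}
\chi\le\vp+Nb-\log v\le\ell(1-\log|\rho|),\\
\fint_{B_0}\chi\ge-\ell,\qquad \al_\chi^k\ge c\,\ell^kv\,|\rho|^{-1/2}\om^k .
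\end{gather*}
\end{lem}

\begin{proof}
Let $p\ge2k$, so that $v<\infty$ by \ref{prel}(iii). Put $\phi=\vp+Nb-\log v$. Then $\phi\le N+p\log(N/|\rho|)$. Choose $y$ with $|\rho|^pe^\vp\ge N^pv/2$ at $y$, and put $T=N/|\rho(y)|$. Let $B$ be a ball about $y$ whose radius is a small fixed multiple of $1/T$. On $B$ we have $\vp\le\vp(y)+(p+1)\log2$. By the mean value inequality, $\vp>\vp(y)-C_p$ on half of $B$. So for $O=B\cap\{\phi>-C_p-1\}$,
\[
\int_O\al_\phi^k\ge c_p\,v\,T^{p-2k}=:3a .
\]

Let $\nu$ be the probability measure proportional to $|\rho|^{-1/2}\om^k$, and let $\nu_j\uparrow\nu$ be smooth with compact support. Approximate $\phi$ as in \ref{appr}, on sublevel sets exhausting $Z$. With $\Om=\Om_j$, solve
\[
\Om_u^k=e^u\Om^k+a\,e^{u/j}\nu_j
\]
by \ref{GL}. The maximum principle gives $u\le0$. The comparison principle gives
\[
\int_{u<-1}\Om^k\le\int_{u<-1}\Om_u^k\le e^{-1}\int_{u<-1}\Om^k+a,
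\]
so $\int_{u<-1}\Om^k\le2a$. By \eqref{lsc}, $u\ge-1$ somewhere on $O$ when $j$ is large. A subsequence of $\phi_j+u$ therefore converges to an $\al$-psh function $\chi\le\phi$ with $\sup_{\bar B}\chi\ge-C_p-2$. Since $\phi_j$ is locally uniformly bounded above, \ref{prel}(ii) gives $\al_\chi^k\ge a\nu$.

As $\partial Z$ is smooth, $B$ is joined to $B_0$ by a Harnack chain of $O(1+\log T)$ balls, on which $|\rho|$ is at least a fixed multiple of $|\rho(y)|$. On these balls $\chi\le C_p'T$. The mean value inequality along the chain gives $\fint_{B_0}\chi\ge-C_p''T^q$, with $q\ge1$ independent of $p$. Take $\ell=(C_p''+p+1)T^q$ and $p=k(q+2)$.
\end{proof}

\subsection{Hadamard's inequality for bounded potentials}

For smooth functions the next lemma is a matrix inequality.

\begin{lem}\label{Had}
Let $\Phi$ be locally bounded and psh on an open subset of $\BC_t\times\BC^n_z$, and put $T=dd^c\Phi$. Suppose that $T^n\wedge dd^c|t|^2\le g\,dV$ with $g$ upper semi-continuous. Then $T^{n+1}\le C_n\,g\,\Phi_{t\bar t}\,dV$ as measures.
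\end{lem}

\begin{proof}
The statement is local, so we may take $g$ constant. Let $\kappa\ge0$ be a test function supported in a relatively compact product $Q\times B$. Let $D_i$ be the discs of radius $r$ which meet $Q$ and are centered on the lattice $4r\mathbb Z^2$. Let $\Phi+w$ be the balayage of $\Phi$ in $\bigcup D_i\times B$, and put $T_r=T+dd^cw$. Then $T_r^{n+1}=0$ on this union, and $w=0$ outside its closure. On each horizontal disc, $\Phi+w$ lies below the Poisson integral of $\Phi$. Hence
\begin{equation}\label{H1}
r^{-2}\int\kappa w\,dV\le C\int\kappa\,\Phi_{t\bar t}\,dV+o(1)\qquad(r\to0).
\end{equation}

Also $0\le w\le\sup_{|t'-t|\le2r}\Phi(t',z)-\Phi$, so $w\to0$ in capacity. Let $\Theta$ be any product of $n$ factors chosen from $T$, $T_r$ and the Euclidean form. For a test function $\kappa_1$, integration by parts shows that
\[
\int d(\kappa_1w)\wedge d^c(\kappa_1w)\wedge\Theta\to0 .
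\]
Choose a smooth periodic $q$ with $dd^cq\ge dd^c|t|^2$ on the closed unit disc, and put $q_r=q(t/r)$. Then
\begin{align*}
I:=r^{-2}\int\kappa_1^2w^2\,dd^c|t|^2\wedge\Theta
&\le\int\kappa_1^2w^2\,dd^cq_r\wedge\Theta\\
&=-2\int\kappa_1w\,d(\kappa_1w)\wedge d^cq_r\wedge\Theta\le o(1)\sqrt I ,
\end{align*}
so $I\to0$.

Let $G=G_0(t/r)$ be a periodic cut-off function, supported in the discs and equal to $1$ on the concentric discs of radius $r/2$. Put $\Theta'=\sum_{i=0}^nT^i\wedge T_r^{n-i}$. Then
\[
\int\kappa G\,T^{n+1}=-\int w\,dd^c(\kappa G)\wedge\Theta'
\le Cr^{-2}\int\kappa w\,dd^c|t|^2\wedge\Theta'+o(1),
\]
where the terms $d\kappa\wedge d^cG$ are handled by Cauchy--Schwarz and $I\to0$. Now $\Theta'-(n+1)T^n$ is the product of $dd^cw$ with a closed positive current, and $w\,dd^cw\le\frac12dd^cw^2$. Integrating by parts and using $I\to0$ again, we may replace $\Theta'$ by $(n+1)T^n$ in the upper bound. By \eqref{H1},
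\[
\int\kappa G\,T^{n+1}\le Cg\int\kappa\,\Phi_{t\bar t}\,dV+o(1).
\]
Sum over a fixed number of translates of the lattice for which $\sum G\ge1$.
\end{proof}

\section{Positivity of twisted K\"ahler--Einstein metrics}\label{S3}

\subsection{The energy of an envelope}

Let $\Om\ge0$ be a smooth closed form on an $n$-dimensional manifold, and let $\kappa\le0$ be a smooth $\Om$-psh function with compact support. For $\Om$-psh functions $u$ with $\kappa\le u\le0$, put
\[
e(u)=\frac1{n+1}\sum_{i=0}^n\int(-u)\,\Om_u^i\wedge\Om^{n-i}.
\]
This is the negative of the Monge--Amp\`ere energy (cf.\ \cite{BB}). Integration by parts gives
\begin{equation}\label{conc}
\int(u-v)\,\Om_u^n\le e(v)-e(u)\le\int(u-v)\,\Om_v^n .
\end{equation}
Let $K$ be compact, let $\omicron:K\to(-\infty,+\infty]$ be continuous, and suppose $\kappa\le\omicron-R$ on $K$. For $s\le R$, let $u_s$ be the regularized supremum of the $\Om$-psh functions $u\le0$ with $u\le\omicron-s$ on $K$. Let $\mu(s)$ be the mass of $\Om_{u_s}^n$ on $K_s=K\cap\{u_s=\omicron-s\}$.

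\begin{lem}\label{layer}
The function $\mu$ is increasing, and $e(u_R)=\int_{-\infty}^R\mu(s)\,ds$.
\end{lem}

\begin{proof}
By balayage, $\Om_{u_s}^n$ is carried by $K_s\cup\{u_s=0\}$. Let $s<s'$. Then $0\le u_s-u_{s'}\le s'-s$. This difference vanishes on $\{u_{s'}=0\}$, and equals $s'-s$ on $K_s$ outside a pluripolar set. So \eqref{conc} gives
\[
(s'-s)\mu(s)\le e(u_{s'})-e(u_s)\le(s'-s)\mu(s').
\]
Finally $u_s=0$ for $s\ll0$.
\end{proof}

Fix $0<\tau<1$ and put $\lam=(n+1)\tau$. For $\ell$ large and $(\delta,r)$ in a bounded subset of $\mathbb R^n\times\mathbb R$, put
\[
K(\delta)=\Big\{w\in\BC^n;\ \sum e^{\ell-\delta_i}|w_i|^2\le1\Big\},\qquad R=\lam\ell+r .
\]
For $0\le s\le R$, let $G_s$ be the largest psh function with $G_s\le|w|^2$ on $\BC^n$ and $G_s\le-s$ on $K(\delta)$. Let $\mu_0(s)$ be its Monge--Amp\`ere mass on $K(\delta)$.

\begin{lem}\label{model}
We have $G_s=-s$ on $K(\delta)$ and $G_s=|w|^2$ for $|w|^2\ge3\lam/2$. As $\ell\to\infty$, uniformly in $(\delta,r)$, we have $\mu_0(0)\to0$ and
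\[
\lam^{-n}\int_0^R\mu_0(s)\,ds=C(\ell)+r+\tau\sum\delta_i+o(1),
\]
where $C(\ell)$ does not depend on $(\delta,r)$.
\end{lem}

\begin{proof}
We use Legendre transforms in the variables $\log|w_i|^2$. Let $\xi\in\mathbb R_+^n$ be the dual variable and $|\xi|=\sum\xi_i$. The transform of $G_s$ is the maximum of
\[
\sum(\xi_i\log\xi_i-\xi_i)\quad\text{and}\quad s+\sum\xi_i\big(\log(\xi_i/|\xi|)-\ell+\delta_i\big).
\]
The second function is the larger one on $P_s=\{H\le s\}$, where
\[
H(\xi)=\ell|\xi|-\xi\cdot\delta+|\xi|\log|\xi|-|\xi| .
\]
Thus $\mu_0(s)=n!\operatorname{vol}P_s$, and $G_s=|w|^2$ when $(|w_i|^2)_i\notin P_s$. Moreover $P_s\subset\{|\xi|\le\lam+o(1)\}$, and
\[
\int_0^R\mu_0=n!\int(R-H)_+\,d\xi+o(1)=n!\int_{|\xi|\le\lam}(R-H)\,d\xi+o(1).
\]
The simplex $\{|\xi|\le\lam\}$ has volume $\lam^n/n!$ and barycenter $(\tau,\dots,\tau)$.
\end{proof}

\subsection{Adding a small multiple of the canonical bundle}

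Let $f:X\to Y$ be as in Theorem \ref{KE}, with psh exhaustion $\rho$, and put $X^c=\{\rho<c\}$. A \emph{chart} at $x$ is a coordinate system $w$ on the fiber through $x$, centered at $x$ and defined near $B_w=\{|w|^2\le2\lam\}$. Put $J_w=(dd^c|w|^2)^n/\om^n$. In this subsection $\al$ is any smooth closed real $(1,1)$-form on $X$.

\begin{dfn}
Let $\phi$ be $\al$-psh on $X^c$. A pair $(w,a)$ is \emph{admissible} at $x$ if $w$ is a chart at $x$ with $B_w\subset X^c$, and $a$ is a potential of $\al$ near $B_w$ with $a+\phi<|w|^2$ on $B_w$. We set
\[
W\phi(x)=\inf_{(w,a)}\big(-a(x)+\tau\log J_w(x)\big).
\]
\end{dfn}

Admissibility is an open condition, so $W\phi$ is upper semi-continuous. One should think of $W\phi$ as $\phi+\tau\log(\al_\phi^n/\om^n)$. The next result plays the role of the Ohsawa--Takegoshi theorem.

\begin{prop}\label{step}
Let $\phi$ be $\al$-psh on $X^c$, and let $\phi'$ be the largest $(\al+\tau\theta)$-psh function on $X^c$ below $W\phi$. Let $w$ be a chart at $x\in X_y\cap X^c$. Let $\psi$ be $\al$-psh on an open subset of $X_y$ containing $X_y\cap X^c$ and $B_w$. Suppose that $\psi\le\phi$ on $X_y\cap X^c$, that $\psi$ is finite and continuous near $x$, and that $\al_\psi\ge dd^c|w|^2$ on $B_w$. Then
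\[
\phi'(x)\ge\psi(x)+\tau\log J_w(x).
\]
\end{prop}

\begin{proof}
(1) We use Magn\'usson's form \cite[Theorem 1.1]{Ma} of the Poletsky--Rosay theorem. Let $\gamma$ be a difference of K\"ahler forms and $g$ a continuous function. For a closed holomorphic disc $D$, let $A$ be a potential of $D^*\gamma$. Then
\[
x\longmapsto\inf_{D(0)=x}\Big(\fint_{|\zeta|=1}(A+g\circ D)-A(0)\Big)
\]
is the largest $\gamma$-psh function below $g$, possibly $\equiv-\infty$. Take $\gamma=\al+\tau\theta$. It suffices to prove, for $g>W\phi$ continuous and $D$ a disc in $X^c$ centered at $x$, that
\begin{equation}\label{disc}
A(0)+\psi(x)+\tau\log J_w(x)\le\fint_{|\zeta|=1}(A+g\circ D).
\end{equation}

Pull the family $X^c\to Y$ back by $f\circ D$. The disc becomes a section; let $M$ be the component containing it. This is a K\"ahler manifold. By \cite{S1}, the section has a tubular neighborhood with coordinates $(\zeta,z)$ in which it is $\{z=0\}$. Let $a_0$ be a potential of $\al$ on this tube. We may take $A=(a_0-\tau\log J_z)|_{z=0}$.

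Cover the unit circle by finitely many closed arcs, each with a continuous family of admissible pairs $(w',a)$ at the points $D(\zeta)$, such that $-a+\tau\log J_{w'}<g$ there. Choose $c_1<c_2<c_3<c$ so that $\{\rho<c_1\}$ contains the tube and all the balls $B_{w'}$.

\smallskip
(2) Apply \ref{appr} to $\phi$ near $\{\rho\le c_3,\ |\zeta|\le1\}\subset M$. For large $j$ the pairs above stay admissible, the hypotheses on $\psi$ persist, and the potentials change by $O(\eta_j)$. So we may assume that $\al_\phi$ pulls back to $\Om+[E]$ on a modification $\widetilde M$, with $\Om$ K\"ahler. Since $\phi(x)\ge\psi(x)$, the modification is an isomorphism near $x$.

Fix $\ell$ large. Choose a smooth function $\kappa=\kappa(\rho)\le0$ which vanishes for $\rho\ge c_2$, and which for $\rho\le c_1$ is a constant lying below all the obstacles that follow. Add to $\phi$ a convex increasing function of $\rho$ which vanishes on the tube and on the balls $B_{w'}$, so that $\kappa$ becomes $\Om$-psh. None of our hypotheses is affected.

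\smallskip
(3) Over $\{|\zeta|<1\}$, let $U$ be the regularized supremum of the $\Om$-psh functions $u\le0$ such that
\[
\limsup\,(a_0+\phi+u)\le-\lam\ell\quad\text{along }\{|\zeta|=1,\ |z|^2<e^{-\ell}\}.
\]
Then $\kappa\le U\le0$. The maximum principle on the discs $z=\text{const}$ gives
\begin{equation}\label{tube}
a_0+\phi+U\le-\lam\ell\quad\text{on }\{|\zeta|<1,\ |z|^2<e^{-\ell}\}.
\end{equation}
By balayage and \eqref{contact}, $\Om_U^{n+1}\le\Om^{n+1}$. The fiberwise energy $e(U_\zeta)$ is bounded, and its $dd^c$ is the direct image of $(\Om^{n+1}-\Om_U^{n+1})/(n+1)$. So it agrees almost everywhere with a subharmonic function $\hat e$.

The value $\hat e(0)$ is the limit of the means over small circles. By monotone continuity of mixed Monge--Amp\`ere products with one unbounded factor \cite[III.4]{D2}, it is the energy integral over the divisor $\{\zeta=0\}$ of $\widetilde M$. Every component contributes non-negatively. Hence $\hat e(0)\ge e(U|_F)$, where $F$ is a desingularization of the component through $x$.

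\smallskip
(4) We bound $\hat e$ on the circle. Discarding finitely many points, let $|\zeta_0|=1$ be such that $\widetilde M_{\zeta_0}$ is a smooth fiber and a modification of $M_{\zeta_0}$. Let $(w',a)$ be the pair chosen at $\zeta_0$. After a unitary change of $w'$, the ball $\{|z|^2\le e^{-\ell}\}$ lies in the interior of an ellipsoid $K=K(\delta)$ with $\sum\delta_i=\log(J_{w'}/J_z)+o(1)$. Here and below, $J_{w'}$ and $J_z$ are evaluated at $D(\zeta_0)$. Form the envelopes $u_s$ on $\widetilde M_{\zeta_0}$ with
\[
\omicron=-a-\phi,\qquad R=\lam\ell+\sup_K(a_0-a).
\]
For $s\ge0$ we have $a+\phi+u_s\le G_s$ on $B_{w'}$, because the maximum of the two functions glues with $G_s$ across $\partial B_{w'}$. Equality holds on $K_s$, so $\mu(s)\le\mu_0(s)$ by \eqref{contact}. For $s<-1$ the set $K_s$ is empty. By \ref{layer} and \ref{model}, uniformly in $\zeta_0$,
\begin{equation}\label{upper}
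\lam^{-n}e(u_R)\le C(\ell)+(A+g\circ D)(\zeta_0)+o(1).
\end{equation}

We claim that $\limsup_{\zeta\to\zeta_0}e(U_\zeta)\le e(u_R)$. Let $\eta>0$. By \cite{BK} and Dini's lemma, there is a smooth strictly $\Om$-psh function $v$ on the fiber with $u_R-\eta\le v<0$, and with $a_0+\phi+v<-\lam\ell$ on $\{|z|^2\le e^{-\ell}\}$. Extend $v$ smoothly. For $A_2\gg A_1\gg0$, the function
\[
\max\big(v+A_1|\zeta-\zeta_0|^2+A_2\operatorname{Re}(\zeta\bar\zeta_0-1),\ \kappa\big)
\]
is $\Om$-psh near the fiber, extends by $\kappa$ over the unit disc, and is a competitor for $U$. Its fiberwise energy is continuous at $\zeta_0$, where it is at most $e(u_R)+O(\eta)$. This proves the claim. Hence
\[
\lam^{-n}\hat e(0)\le C(\ell)+\fint_{|\zeta|=1}(A+g\circ D)+o(1).
\]

\smallskip
(5) We bound $\hat e(0)$ from below. After a unitary change of $w$, the ball $\{|z|^2<e^{-\ell}\}$ of the central fiber contains $K=K(\delta)$ with $\sum\delta_i=\log(J_w/J_z)(x)+o(1)$. Form the envelopes $u_s$ on $F$ with
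\[
\omicron=\psi-|w|^2-\phi,\qquad R=\lam\ell+\inf_K(a_0+\psi-|w|^2).
\]
By \eqref{tube}, $U|_F\le u_R$. For $0\le s\le R$, the function $\psi+G_s-|w|^2$, extended by $\psi$ outside $B_w$, is $\al$-psh and lies below $\phi$. So it lies below $\phi+u_s$, with equality on $K$ outside a pluripolar set. Its curvature current dominates $dd^cG_s$. Thus $\mu(s)\ge\mu_0(s)$ by \eqref{contact}, and
\[
\lam^{-n}\hat e(0)\ge\lam^{-n}e(u_R)\ge C(\ell)+A(0)+\psi(x)+\tau\log J_w(x)-o(1).
\]
Compare with (4) and let $\ell\to\infty$ to obtain \eqref{disc}.
\end{proof}

\subsection{Proof of Theorem \ref{KE}}

Let $\psi\not\equiv-\infty$ be a subsolution on a component $Z$ of a fiber. By \ref{prel}(ii) and (iii), it suffices to prove the following for all $c$ and for arbitrarily small $\eta>0$. After replacing $\beta$ by $\beta+\eta\om$, there is an $\al$-psh fiberwise subsolution on $X^c$ which is at least $\psi-\eta$ on $Z\cap X^c$.

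\smallskip
(1) We first improve $\psi$. Take $\psi_j$ and $\Om=\Om_j$ from \ref{appr}, on a sublevel set of $Z$ beyond level $c$. Put $\eta=\eta_j$ and replace $\beta$ as above. The function $v=\psi-\psi_j\le0$ is $\Om$-psh, and $\Om_v^n\ge e^vg\,\Om^n$, where $g=e^{\psi_j}\om^n/\Om^n$ is continuous. So $v'=(1-\sigma)v$ satisfies
\[
\Om_{v'}^n\ge e^{v'}\max(g^{1-\sigma},\sigma^n)\,\Om^n .
\]
For small $\sigma>0$ there is a smooth $g'$ with $g<g'<e^\eta\max(g^{1-\sigma},\sigma^n)$. Solve $\Om_u^n=e^ug'\,\Om^n$ by \ref{GL}. The maximum principle gives $u\ge v'-\eta$. Hence $\psi'=\psi_j+u\ge\psi-\eta$.

The function $e^{\psi'}$ is continuous. The current $\al_{\psi'}$ is a K\"ahler current, and off its poles it is smooth with $\al_{\psi'}^n>e^{\psi'}\om^n$. Patch it with a small multiple of $\om$ near the poles. We obtain a continuous form $\gamma>0$ with
\[
\al_{\psi'}\ge\gamma,\qquad\gamma^n>e^{\psi'}\om^n .
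\]
Put $\psi'=-\infty$ on the other components of the fiber.

\smallskip
(2) Choose $C$ with $\al+C\om\ge0$ on $X^c$, and put $\al_k=\al+(1-\tau)^kC\om$. Let $\phi_0=\sup\psi'$. If $\phi_k$ is $\al_k$-psh, then $(1-\tau)\phi_k$ is psh with respect to $(1-\tau)\al_k+\tau\beta=\al_{k+1}-\tau\theta$. Let $\phi_{k+1}$ be the largest $\al_{k+1}$-psh function below $W((1-\tau)\phi_k)$.

For small $\tau$, every $x\in Z\cap X^c$ has a chart with $dd^c|w|^2\le(1-\tau)\gamma$ on $B_w$ and $J_w(x)\ge e^{\psi'(x)}$. Applying \ref{step} to $(1-\tau)\psi'$, we get $\phi_k\ge\psi'$ on $Z\cap X^c$ by induction.

Put $P=C_1-2n\log(c-\rho)$. We claim that $\phi_k\le P$, with $C_1$ independent of $k$ and $\tau$. Given $x$, use the chart $w=C_2z/(c-\rho(x))$, where $z$ is taken from a fixed atlas and centered at $x$, and $C_2$ is large. If $\phi_k\le P$, Taylor's formula gives
\[
W((1-\tau)\phi_k)(x)\le(1-\tau)P(x)+\tau\log J_w(x)\le P(x)
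\]
once $C_1$ is large. This proves the claim.

\smallskip
(3) Put $\phi^\tau=(\limsup_k\phi_k)^*$. It is $\al$-psh. By Hartogs' lemma, a pair admissible for $(1-\tau)\phi^\tau$ stays admissible, after small perturbations, for $(1-\tau)\phi_k$ with $k$ large. Hence $\phi^\tau\le W((1-\tau)\phi^\tau)$. Put $\phi=(\limsup_{\tau\to0}\phi^\tau)^*$. It is $\al$-psh, and $\phi\ge\psi'$ on $Z\cap X^c$.

Suppose that $q$ is smooth and $\phi-q$ has a strict finite local maximum at $x$. Along a sequence $\tau\to0$, the functions $\phi^\tau-q$ have local maxima at points $x_\tau\to x$, on a fixed neighborhood, with $\phi^\tau(x_\tau)\to\phi(x)$. Let $H>\al_q(x)$ be a constant positive form in the fiber coordinates. Use the linear chart at $x_\tau$ with $dd^c|w|^2=H$. For small $\tau$, Taylor's formula gives
\[
\phi^\tau(x_\tau)\le(1-\tau)\phi^\tau(x_\tau)+\tau\log(H^n/\om^n)(x_\tau).
\]
Thus $e^{\phi}\om^n\le\al_q^n$ at $x$ along the fiber. As in \ref{prel}(ii), $\phi$ is a subsolution on every fiber. \qed

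\section{Extension of metrics of adjoint type}\label{S4}

\subsection{The K\"ahler--Einstein potentials}

We turn to Theorem \ref{EXT}. Since we can take a finite maximum at the end, it is enough to treat one component of the central fiber.

\begin{setup}\label{set}
Normalize the exhaustion so that $\rho\ge-1$, $X^\circ\Subset\{\rho<0\}$, and $0$ is a regular value of $\rho$ and of $\rho|_{X_0}$. We now write $X$ for a component of $\{\rho<0\}$. Let $S$ be a component of its central fiber on which $\psi\not\equiv-\infty$. We may assume $\psi\le0$ on $S$. Put $b=e^\rho$.

For $0<\ep<1$ put $\al=\theta+\theta_L+\ep\om$. By \cite{BK}, $\vp_L$ has smooth $(\theta_L+\ep\om/2)$-psh approximations $\vp_{L,\ep}$ on a larger sublevel set, bounded uniformly in $\ep$. For $N>0$, let $\Phi^N$ be on each fiber of $X$ the largest subsolution of
\[
\al_\Phi^n=e^{\Phi-Nb-\vp_{L,\ep}}\,\om^n .
\]
Put $\vp^N=\Phi^N-Nb$ and $\mu^N_t=e^{\vp^N-\vp_{L,\ep}}\om^n|_{X_t}$.
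\end{setup}

Constants written $C$ or $c_0$ below do not depend on $\ep$ or $N$. We record four facts.

(a) By \ref{prel}, $\vp^N$ is increasing and concave in $N$, and $e^{\vp^N}\le C(N+\rho^{-2})^n$.

(b) The function $(x,s)\mapsto\Phi^{\exp\operatorname{Re}s}(x)$ is $\al$-psh on $X\times\BC$. This is Theorem \ref{KE} for $X\times\BC\to\BC^2$, since $e^{\rho+\operatorname{Re}s}$ is psh.

(c) There are a proper analytic subset $\Sigma\subset X$ and an $\al$-psh function $\phi_*$, smooth off $\Sigma$, such that $\Phi^N-\phi_*$ is non-negative and tends to $+\infty$ along $\Sigma$. Indeed, apply Theorem \ref{KE} with $\ep/2$ on a larger sublevel set. The result is not $\equiv-\infty$, since $\psi$ minus a constant is a subsolution. By \ref{appr} we get $\phi_1$ with analytic poles and $\al_{\phi_1}\ge\ep\om/4$. Up to a constant, $\phi_1$ is a fiberwise subsolution. Take $\phi_*=(1+\eta)\phi_1-\text{const}$, with $\eta>0$ small.

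(d) By balayage, $\al_{\Phi^N}^n=\mu_t^N$ on $X_t\sm\Sigma$.

All currents below are restricted to $X\sm\Sigma$. The comparison principle holds in the following form. Let $u$ be the sum of $\Phi^N$ and a smooth psh function. Let $v\le u+O(1)$ be $\al$-psh on an open subset of $X$ in which $\{u<v\}$ is relatively compact. Then
\begin{equation}\label{comp}
\int_{u<v}\al_v^{n+1}\le\int_{u<v}\al_u^{n+1}.
\end{equation}
To see this, lower $\phi_*$ so that $\phi_*\le u$, and replace $v$ by $\max(v,\phi_*)$. Apply the usual principle on $X\sm\Sigma$ to $(1-\eta)v+\eta\phi_*$, and let $\eta\to0$.

\begin{lem}\label{mass}
Let $N\ge1$, $\Om=\al_{\Phi^N}$ and $\vp=\vp^N$. Let $\kappa$ be a real test function in one of finitely many fixed charts $(t,z)$. Then, as distributions on the whole chart,
\[
\kappa^2\Om^{n+1}\le C(\kappa^2e^\vp)_{t\bar t}\,dV+C'\big(N\kappa^2+|\kappa_t|^2+|\kappa\kappa_{t\bar t}|\big)e^\vp\,dV .
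\]
In particular $\int_K\Om^{n+1}\le C_{K,K'}N\int_{K'}e^\vp\om^{n+1}<\infty$ for open sets $K\Subset K'\Subset X$.
\end{lem}

\begin{proof}
By (d) and \ref{Had}, $\Om^{n+1}\le Ce^\vp(\vp_{t\bar t}+C'N)\,dV$ off $\Sigma$. For smooth $\vp$,
\[
(\kappa^2e^\vp)_{t\bar t}=e^\vp\big(\kappa^2\vp_{t\bar t}+|\kappa\vp_t+2\kappa_t|^2-2|\kappa_t|^2+2\kappa\kappa_{t\bar t}\big).
\]
Apply this to convolutions of $\vp$ and drop the square. The measures $e^\vp(\vp_{t\bar t}+C'N)\,dV$ are positive and converge off $\Sigma$, so the inequality passes to the limit.
\end{proof}

\subsection{A Harnack inequality for local volumes}

Let $\Lambda\ge16$ be large, and let $X'$ be the component of $\{\rho+\Lambda|t|<0\}$ containing $S$. A smooth lift of the radial vector field retracts this cone onto $X_0$. Hence $X'\cap X_0=S$. For $c\ge-1$ put
\[
I(N,c,r)=\fint_{|t|=r}\mu_t^N\big(X'\cap\{\rho\le c\}\big).
\]

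\begin{lem}\label{flux}
Let $\delta>0$ and $N\delta^2\ge1$. For almost every $r>0$ with $c+2\delta+\Lambda r<0$,
\begin{multline*}
C^{-1}N\delta^2I(N,c,r)\le N\mu_0^N\big(S\cap\{\rho\le c+\delta\}\big)+I(4N,c+2\delta,r)\\
+N\int_0^rI(N,c+2\delta,r')\,(r-r')\,dr' .
\end{multline*}
The constant $C$ is also independent of $\Lambda$, $c$, $\delta$ and $r$.
\end{lem}

\begin{proof}
(1) We construct a cut-off function. Put $\Om=\al_{\Phi^N}$, $R=e^{c+\delta}<1$, and
\[
u=\Phi^N-\inf_{0\le s\le\delta}\big(\Phi^{Ne^s}-NRs\big).
\]
By (b) and Kiselman's minimum principle \cite{Ki}, the infimum is $\al$-psh. So $dd^cu\le\Om$. By (a), $0\le u\le N$. By concavity in $N$, $u$ vanishes on the plurifine open complement of
\[
F=\{\Phi^{4N}-\Phi^N\le3NR\}\subset\{\rho\le c+\delta\}.
\]
Taking $s=\delta$, we find on $\{\rho\le c\}$ that
\begin{equation}\label{ulow}
u\ge Ne^c(\delta e^\delta-e^\delta+1)-(\vp^{4N}-\vp^N)\ge\frac{N\delta^2}{2e}-e^{\vp^{4N}-\vp^N}.
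\end{equation}

(2) We show that $\Sigma$ can be ignored in integrations by parts. In this step, bounds may depend on all the parameters. Let $w$ be $\Om$-psh with $-A\le w\le0$. Put $\eta=\min(1,N(1-R))$ and $w'=\eta(e^w-1)$. Then $\Om_{w'}\ge\eta e^{-A}dw\wedge d^cw$. For $v=\Phi^N+w'/2+3NR+\eta$ we have
\[
F\subset\{\Phi^{4N}<v\}\subset\{3Nb<3NR+\eta\}\Subset X,
\]
and $\al_v^{n+1}\ge2^{-n-1}\Om_{w'}\wedge\Om^n$. By \eqref{comp} and \ref{mass}, the integral $\int_Fdw\wedge d^cw\wedge\Om^n$ has a finite bound which depends on $w$ only through $A$.

This applies to $w=-u$. With $g=\Phi^N-\phi_*$, it also applies to both maxima in
\[
\chi_k=1+\max(-4^{-k}g,-2)-\max(-4^{-k}g,-1).
\]
These functions vanish near $\Sigma$, and their differentials are carried by disjoint sets. So $\chi=J^{-1}\sum_{k=1}^J\chi_k$ tends to $1$ off $\Sigma$ as $J\to\infty$, and $\int_Fd\chi\wedge d^c\chi\wedge\Om^n=O(1/J)$.

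Let $\Gamma(t)\ge0$ be a test function on the disc $\{c+2\delta+\Lambda|t|<0\}$. On $X'$,
\begin{multline*}
\int u\chi\,dd^c\Gamma\wedge\Om^n=\int\Gamma\chi\,dd^cu\wedge\Om^n\\
+\int\big(\Gamma\,d\chi\wedge d^cu-u\,d\Gamma\wedge d^c\chi\big)\wedge\Om^n .
\end{multline*}
All integrands are carried by $F$. The last integral tends to $0$ by Cauchy--Schwarz. Using (d), we obtain on this disc
\begin{equation}\label{super}
dd^c\int_{X'\cap X_t}u\,d\mu_t^N\le t_*\big(\mathbf 1_{F\cap X'}\,\Om^{n+1}\big).
\end{equation}

(3) Choose test functions $\kappa_i$ in the fixed charts, supported in $\{\rho<c+2\delta\}$, with $\sum\kappa_i^2\ge1$ on $\{\rho\le c+\delta\}$ and with derivatives of order $j\le2$ bounded by $C\delta^{-j}$. Put
\[
H(t)=\int_{X'\cap X_t}u\,d\mu_t^N-C\sum_i\int_{X'\cap X_t}\kappa_i^2e^{\vp^N}dV_z .
\]
By \eqref{super} and \ref{mass}, for a suitable $C$,
\[
H_{t\bar t}\le C'N\mu_t^N\big(X'\cap\{\rho\le c+2\delta\}\big).
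\]
Since $\vp^N$ is upper semi-continuous and $u\le N$,
\[
\limsup_{t\to0}H(t)\le N\mu_0^N\big(S\cap\{\rho\le c+\delta\}\big).
\]
Now apply Jensen's formula to $H$, use $r'\log(r/r')\le r-r'$, and insert \eqref{ulow}.
\end{proof}

Let $p$ be the exponent given by \ref{spread} for $Z=S$. Our normalizing constant is
\[
V=V_\ep=\sup_{N\ge1}\ N^{-p}\sup_S|\rho|^pe^{\vp^N}.
\]
It is finite by (a), and positive because $\psi$ minus a constant is a subsolution.

\begin{prop}\label{Har}
One can fix $\Lambda$, independently of $\ep$, so that for every compact $K\subset X'$ and all $N\ge1$,
\[
\int_Ke^{\vp^N}\om^{n+1}\le C_KN^pV .
\]
\end{prop}

\begin{proof}
We use a weighted norm as in Nagumo's proof of the Cauchy--Kovalevskaya theorem. Put $D=-c-\Lambda r$ and
\[
M=\sup_{N,c}\ \operatorname*{ess\,sup}_r\ N^{-p}D^{p+2}I(N,c,r),
\]
over the range $D>0$, $ND^2\ge\Lambda$. By (a), $M<\infty$. Apply \ref{flux} with rational $\delta$ increasing to $D/4$; we may assume $\Lambda>16$. For $r'\le r$ the triple $(4N,c+D/2,r')$ is in the range, with $D$ replaced by $D/2+\Lambda(r-r')$, and the same bounds hold for smaller $\delta$. Hence
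\begin{multline*}
ND^2I(N,c,r)\le CN^p\Big(NVD^{-p}+MD^{-p-2}\\
+NM\int_0^\infty(D/2+\Lambda s)^{-p-2}s\,ds\Big).
\end{multline*}
It follows that $M\le C(V+M/\Lambda+M/\Lambda^2)$. For large $\Lambda$ we get $M\le CV$. This gives the assertion for $N\ge N_K$, and then for all $N\ge1$ by monotonicity.
\end{proof}

\subsection{Proof of Theorem \ref{EXT}}

Put $\Psi_\ep=\Phi^1-\log V$.

\smallskip
(1) We bound $\Psi_\ep$ from below on $S$. Apply \ref{spread} on $S$ to $\vp^N$, with $N$ chosen so that $v\ge V/2$. The $\al$-psh function $\chi_\ep=(1-1/\ell)\psi+\chi/\ell$ satisfies
\[
\chi_\ep\le1-\log|\rho|,\qquad\al_{\chi_\ep}^n\ge c_0V|\rho|^{-1/2}\om^n,
\]
and its mean on a fixed ball is at least $-C$. For $0<\sigma\le1/2$, the function $(1-\sigma)\psi+\sigma\chi_\ep+\log V-C_\sigma$ is therefore a subsolution for $N=1$. Thus
\begin{equation}\label{low}
\Psi_\ep\ge\psi+\sigma\chi_\ep-C_\sigma\quad\text{on }S .
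\end{equation}
By \ref{Har}, the functions $\Psi_\ep$ are locally uniformly bounded above on $X'$. By \eqref{low} they form a bounded subset of $L^1_{\rm loc}(X')$.

\smallskip
(2) We bound $\Psi_\ep$ from above on all of $X$. Fix $\inf_Sb<a<a'<1$. Fix $\Lambda'$ so large that $K=X'\cap\{b+\Lambda'|t|^2\le a'\}$ is compact. Then fix a ball $B_0\Subset X'\cap\{b+\Lambda'|t|^2<a\}$.

By (d), Lemma \ref{spread} applies on $Z=X$, with $N=1$, to $\vp^1+|t|^2$. It gives an exponent $p'$ and data $v$, $\ell$, $\chi$. Put $\phi=\Phi^1+|t|^2-\log v$ and
\[
\chi'=(1-1/\ell)\phi+\chi/\ell+\log(v/V).
\]
Then
\[
\chi'\le\Psi_\ep+|t|^2,\qquad\fint_{B_0}\chi'\ge-C,\qquad\al_{\chi'}^{n+1}\ge c_0v\,\om^{n+1}.
\]
Consider
\[
E=X'\cap\big\{\Phi^N+N\Lambda'|t|^2-\log V<\chi'+Na\big\}.
\]
Since $\vp^N\ge\vp^1$, we have $b+\Lambda'|t|^2<a+2/N$ on $E$. By \ref{Har} and Chebyshev's inequality, both $\vp^N-\log V\le C+p\log N$ and $\chi'\ge-C$ hold on half of $B_0$. So we can fix $N$, independently of $\ep$, such that $E\subset K$ and $E$ contains half of $B_0$. By \eqref{comp}, \ref{mass} and \ref{Har},
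\[
v\le C\int_E\al_{\chi'}^{n+1}\le C\int_K\big(\al_{\Phi^N}+N\Lambda'dd^c|t|^2\big)^{n+1}\le C'V .
\]
By the definition of $v$, this gives $\Psi_\ep\le C-p'\log|\rho|$ on $X$.

\smallskip
(3) Choose a sequence $\ep\to0$ along which $\chi_\ep$ converges almost everywhere on $S$ to a quasi-psh function $\chi_0\not\equiv-\infty$. Then $\Psi=(\limsup\Psi_\ep)^*$ is $(\theta+\theta_L)$-psh on $X$. By \eqref{low}, $\psi-\Psi\le C_\sigma-\sigma\chi_0$ almost everywhere on $S$, for every small $\sigma>0$. Skoda's integrability theorem gives $e^{\psi-\Psi}\in L^q_{\rm loc}(S)$ for all $q$. \qed

\section{Positivity of relative pluricanonical bundles and their direct images}\label{S5}

\subsection{The optimal $L^{2/m}$ extension}

We use the following form of the Ohsawa--Takegoshi theorem.

\begin{thm}[{\cite[Theorem 1.3]{Cao}, \cite[Theorem 1.1]{ZZ1}}]\label{OT}
Let $X$ be weakly pseudoconvex and K\"ahler. Let $f$ be a holomorphic map from $X$ to a ball $\BB$ centered at $0$, submersive along $X_0$. Let $(G,h_G)$ be a singular Hermitian line bundle with semi-positive curvature. Every $u\in H^0(X_0,K_{X_0}+G)$ with $\int_{X_0}|u|^2h_G<\infty$ extends to $U\in H^0(X,K_{X/\BB}+G)$ with
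\[
\fint_{y\in\BB}\int_{X_y}|U|^2h_G\le\int_{X_0}|u|^2h_G .
\]
\end{thm}

The next lemma is the argument of \cite{BP} and \cite[4.2.5]{PT}.

\begin{lem}\label{BP}
Let $f:X\to\BB$ be as in {\rm\ref{OT}}, and let $(L,h)$ be as in Theorem {\rm\ref{MT}}. Let $u\in H^0(X_0,mK_{X_0}+L)$ with $\|u\|_m<\infty$. If $u$ extends holomorphically to every sublevel set $X^c$, then it has an extension $U$ to $X$ with
\[
I(U):=\fint_{y\in\BB}\|U|_{X_y}\|_m^{2/m}\le\|u\|_m^{2/m}.
\]
\end{lem}

\begin{proof}
On $X^c$ there is an extension with $I$ finite, obtained by restriction from a larger sublevel set. By Montel's theorem some extension $U$ minimizes $I$. Apply \ref{OT} with $h_G=|U|^{-2(m-1)/m}h^{1/m}$, on the components where $U\not\equiv0$, to get an extension $U'$. By H\"older's inequality,
\[
I(U)\le I(U')\le I(U)^{1-1/m}\big(\|u\|_m^{2/m}\big)^{1/m}.
\]
This proves the bound on $X^c$. Let $c\to\infty$ and use Montel's theorem again.
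\end{proof}

\begin{prop}\label{subm}
If $X$ is weakly pseudoconvex and K\"ahler and $f:X\to Y$ is a submersion, then the fiberwise function $\log B_{m,y}$ is psh on $X$.
\end{prop}

\begin{proof}
We may assume $n\ge1$. Suppose first that $Y$ is a disc centered at $0$, and let $\|u\|_m<\infty$ on $X_0$. Write $h=h_0e^{-m\vp_L}$, where $h_0$ is smooth with curvature $m\theta_L$. Apply Theorem \ref{EXT} on $X^c$ to $\psi=\frac1m\log|u|^2_{\om,h_0}$. The weight $(m-1)\Psi+\vp_L$ defines a semi-positive metric on $(m-1)K_{X/Y}+L$. The section $u$ is square integrable for it, because
\[
|u|^2_{\om,h_0}e^{-(m-1)\Psi}=e^\psi e^{(m-1)(\psi-\Psi)}.
\]
By \ref{OT}, $u$ extends to $X^c$. So \ref{BP} applies.

We conclude as in \cite[\S3.5]{GZ}. Upper semi-continuity follows from Montel's theorem and Fatou's lemma. Let $\gamma$ be a small holomorphic disc in $X$, and pull the family back by $f\circ\gamma$. The new total space is weakly pseudoconvex and K\"ahler. If $\|u\|_m\le1$ on its central fiber and $U$ is the extension above, then
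\begin{align*}
\log|u(\gamma(0))|^2&\le\fint\log|U\circ\gamma|^2\\
&\le\fint\log B_m\circ\gamma+m\log I(U)\le\fint\log B_m\circ\gamma .
\end{align*}
Take the supremum over $u$.
\end{proof}

\subsection{Proof of Theorem \ref{MT}}

(1) The set $f^{-1}(Y_0)$ has full measure, which gives uniqueness. So we may assume that $X$ is weakly pseudoconvex and K\"ahler. Let $B_m^c$ be the fiberwise kernel of $X^c$. The critical values of $f$ on the closure of $X^c$ form a compact set $P_c$, contained in a countable union of submanifolds of positive codimension. Thus $f^{-1}(P_c)$ is closed and locally pluripolar. By \ref{subm}, $\log B_m^c$ is psh outside it.

As in \cite[4.2.7]{PT}, $\log B_m^c$ is locally bounded above near $f^{-1}(P_c)$. Indeed, on a coordinate ball of $X^c$, a section on a smooth fiber extends by Cartan's Theorem B. Lemma \ref{BP} and the mean value inequality then bound it in terms of $\|u\|_m$, independently of the fiber. Hence $\log B_m^c$ extends to a psh weight on $X^c$. These weights decrease with $c$; let $\log B_m$ be their limit. A point $y\in Y_0$ lies in no $P_c$, and $B_{m,y}^c\downarrow B_{m,y}$ by Montel's theorem.

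\smallskip
(2) We may assume $u\ne0$. By (1), $B_m^{-(m-1)/m}h^{1/m}$ is a semi-positive singular metric on $(m-1)K_{X/Y}+L$. Its $L^2$ form on each smooth fiber is $g_m$. So the assertion for $g_m$ is \ref{OT}. If $\|u\|_m<\infty$, then $|u|^2\le\|u\|_m^2B_{m,y}$, whence $g_m(u,u)\le\|u\|_m^2$. Thus $u$ extends, and \ref{BP} gives the assertion for $\|\cdot\|_m$. \qed

\subsection{A consequence and a remark}

\begin{cor}\label{Gr}
In Theorem {\rm\ref{MT}}, suppose that $f$ is a submersion. Let $\gamma_1,\dots,\gamma_r$ be holomorphic sections of $f$, and let $\xi_i$ be a holomorphic section of $-\gamma_i^*(mK_{X/Y}+L)$. Put $\xi_y(u)=\sum\xi_i(y)\cdot u(\gamma_i(y))$. Then the logarithm of the norm of $\xi_y$ dual to $g_m$ is psh on $Y$.
\end{cor}

\begin{proof}
The metric defining $g_m$ is lower semi-continuous and locally bounded below. So the dual norm is upper semi-continuous, by Montel's theorem and Fatou's lemma. The mean value inequality on discs follows from Theorem \ref{MT}(2), exactly as in \ref{subm}.
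\end{proof}

\begin{rem}\label{sharp}
Both hypotheses on $X$ are needed. For $X=\{|z|<e^{-v(t)}\}\subset\BC^2$ with $v$ smooth and $L$ trivial, $\log B_m(t,0)=2m\,v(t)+\text{const}$. This is subharmonic only if $X$ is pseudoconvex. For the twistor family $f:X\to\mathbb P^1$ of a K3 surface, inverse images of discs are weakly pseudoconvex and the fibers have trivial canonical bundle, but $K_{X/\mathbb P^1}=f^*\mathcal O(-2)$ has no semi-positive metric.
\end{rem}

\end{document}
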